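\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\W}{\mathcal{W}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\sr}{\mathsf{r}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
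\newcommand{\ra}{\rangle}
\newcommand{\lA}{\langle\!\langle}
\newcommand{\rA}{\rangle\!\rangle}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ini}{\mathrm{in}}
\DeclareMathOperator{\divv}{div}

\begin{document}

\title{Diffusion-approximation for the Boltzmann equation:\\
transport noise and acoustic damping in the Navier--Stokes limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We obtain the incompressible Navier--Stokes--Fourier system with transport noise as a hydrodynamic limit of the hard-sphere Boltzmann equation. The result holds for renormalized solutions, for large data and for all times, and the convergence is strong in the space variable. The gas is stirred by a random field whose correlation time $\tau$ tends to zero with the Knudsen number $\eps$, at an arbitrary rate. The limit depends on $\gamma=\lim\tau/\eps$. For $\gamma=\infty$ it is the usual Stratonovich system. For finite $\gamma$, and in particular when the field varies on the time scale of the collisions, it is a different system: the noise radiates sound, and an explicit non-local friction appears in the momentum equation.
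\end{abstract}

\tableofcontents

\section{Introduction}

Let $d\in\{2,3\}$ and let $M(v)=(2\pi)^{-d/2}e^{-|v|^2/2}$. We study the Boltzmann equation with a random drift,
\begin{equation}\label{B}
\partial_tF^\eps+\Big(\frac v\eps+\xi^\eps(t,x)\Big)\cdot\nabla_xF^\eps=\frac1{\eps^2}\mathcal Q(F^\eps),\quad(t,x,v)\in\R_+\times\R^d\times\R^d,
\end{equation}
started from a datum $F^\eps_\ini$ at distance $\eps$ from $M$. The collision operator is that of hard spheres:
\[
\mathcal Q(F)=\iint_{\R^d\times\mathbb S^{d-1}}(F'F'_*-FF_*)\,b\,dv_*d\omega,\quad b=|(v-v_*)\cdot\omega|.
\]
Here $F_*,F',F'_*$ are the values of $F$ at $v_*$, $v'=v-((v-v_*)\cdot\omega)\omega$ and $v'_*=v+v_*-v'$. The small parameter $\eps$ is both the Knudsen number and the Mach number. The field $\xi^\eps$ is centred and divergence-free. It has amplitude $\tau^{-1/2}$ and correlation time $\tau=\tau_\eps$, so it approaches a white noise in time.

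When $\xi^\eps=0$, the fluctuations of $F^\eps$ converge to solutions of the incompressible Navier--Stokes--Fourier system. This is the theorem of Golse and Saint-Raymond \cite{GSR04,GSR09}. When $\xi^\eps\ne0$, the Wong--Zakai principle suggests the same system with a Stratonovich transport noise. We show that this prediction is correct if $\tau/\eps\to\infty$, and we find the limit in all other regimes.

The reason why the ratio $\tau/\eps$ matters can be seen on the vector $U^\eps$ of the fluctuations of density, velocity and temperature. It satisfies
\begin{equation}\label{heur}
\partial_tU^\eps+\frac1\eps\W U^\eps+\xi^\eps\cdot\nabla U^\eps=O(1),
\end{equation}
where $\W$ is the operator of linear acoustics. Transport by $\xi^\eps$ does not preserve the constraint $\divv u=0$. In an incompressible fluid, the pressure removes the gradient part of $\xi^\eps\cdot\nabla u$ at once. In a gas, this takes a time of order $\eps$. If the noise is not slower than that, it excites sound waves of finite total energy. These waves leave every bounded set, and the fluid that stays behind is slowed down.

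The case $\tau=\eps^2$ is the scaling of Caillerie and Vovelle \cite{CV} and of Debussche and Vovelle \cite{DV21}. In terms of the total velocity $w=v+\eps\xi^\eps$, the reference state is then the random Maxwellian $M(w-\eps\xi^\eps)$, which is a perturbation of order one of $M$. This is the singular situation studied in those papers for linear collision operators.

\subsection{The driving random term}

Let $\xi_1,\dots,\xi_J\in C^\infty_c(\R^d;\R^d)$ be divergence-free. Let $\pi_1,\dots,\pi_J$ be independent Poisson processes of rate $1/\tau$. Let $z(0)$ be uniform on $\{-1,1\}^J$ and independent of them. We set
\begin{equation}\label{xi}
z_j(t)=(-1)^{\pi_j(t)}z_j(0),\qquad\xi^\eps(t,x)=\frac1{\sqrt\tau}\sum_{j=1}^Jz_j(t)\xi_j(x).
\end{equation}
The pilot process $z$ is a stationary Markov process, with $\E[z_j(t)z_j(s)]=e^{-2|t-s|/\tau}$. With $\tilde\pi_j(t)=\pi_j(t)-t/\tau$, define
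\[
Z^\eps_j(t)=\frac1{\sqrt\tau}\int_0^tz_j(s)ds,\qquad\beta^\eps_j(t)=-\sqrt\tau\int_0^tz_j(s-)d\tilde\pi_j(s).
\]
The $\beta_j^\eps$ are martingales with predictable covariations $\delta_{ij}t$. Since $dz_j=-2z_j(t-)d\pi_j$, we have
\begin{equation}\label{Zbeta}
Z^\eps_j(t)=\beta^\eps_j(t)-\tfrac12\sqrt\tau\,(z_j(t)-z_j(0)).
\end{equation}

\subsection{Renormalized solutions}

We write $G^\eps=F^\eps/M$ and $h(G)=G\ln G-G+1$. The relative entropy and its dissipation are
\[
H(F)=\iint h(F/M)M\,dvdx,\qquad
\mathcal E(F)=\frac14\iiint(F'F'_*-FF_*)\ln\frac{F'F'_*}{FF_*}\,b\,dvdv_*d\omega .
\]

\begin{definition}\label{def:sol}
A solution to \eqref{B} is a non-negative process $F^\eps$ with paths in $C(\R_+;L^1_\loc(\R^{2d}))$ and $F^\eps(0)=F^\eps_\ini$. It is required to be adapted to a filtration for which $z$ is adapted and $(\pi_j)$ is a family of independent Poisson processes, and to satisfy the following two properties almost surely.
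\begin{enumerate}
\item For every $\Gamma\in C^1(\R_+)$ whose derivative has compact support, in the sense of distributions,
\[
\Big(\partial_t+\Big(\frac v\eps+\xi^\eps\Big)\cdot\nabla_x\Big)\Gamma(G^\eps)=\frac{\Gamma'(G^\eps)}{\eps^2M}\mathcal Q(F^\eps).
\]
\item For all $t\ge0$,
\begin{equation}\label{entropy}
H(F^\eps(t))+\frac1{\eps^2}\int_0^t\!\int_{\R^d}\mathcal E(F^\eps)\,dxds\le H(F^\eps_\ini).
\end{equation}
\end{enumerate}
\end{definition}

\begin{remark}[Existence]\label{rk:exist}
As in the deterministic theory, the limit theorem concerns every family of solutions, however it was obtained. We do not reproduce the construction of DiPerna and Lions \cite{DL89,Lions94}, and only indicate why the drift does not affect it. Between two jumps of $z$, the field $\xi^\eps$ is smooth, steady and divergence-free. The characteristics then preserve $dxdv$ and $M$, which gives the mild formulation and \eqref{entropy}. In the variable $w=v+\eps\xi^\eps$, the drift becomes the force term $\divv_w((w\cdot\nabla_x\xi^\eps)F)$, which is covered by the averaging lemma of \cite{DLM91}. An adapted solution is obtained by restarting at each jump from a measurable selection of solutions.
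\end{remark}

\subsection{Main result}

Let $P$ be the Leray projection, $P^\perp=I-P$, and $T_j=\xi_j\cdot\nabla$. Let $c=(1+2/d)^{1/2}$ be the speed of sound. We set
\[
\sigma_\gamma=\Big(1-\frac{c^2\gamma^2}4\Delta\Big)^{-1}\quad\text{for }0\le\gamma<\infty,\qquad\sigma_\infty=0.
\]
If $\divv u=0$, then $T_ju$ and $u\cdot\nabla\xi_j$ have the same divergence, so $P^\perp T_ju=P^\perp(u\cdot\nabla\xi_j)$. The formula
\begin{equation}\label{R}
(\RR_\gamma u,\varphi)=\frac12\sum_{j=1}^J\big(\sigma_\gamma P^\perp T_ju,\;P^\perp T_j\varphi\big)
\end{equation}
therefore defines a bounded, symmetric, non-negative operator $\RR_\gamma$ on the divergence-free fields of $L^2(\R^d)$. The limit system is
\begin{equation}\label{NSF}
\left\{\begin{aligned}
&du+P\divv(u\otimes u)\,dt+\sum_jPT_ju\circ d\beta_j=(\nu\Delta u-\RR_\gamma u)\,dt,\qquad\divv u=0,\\
&d\theta+\divv(u\theta)\,dt+\sum_jT_j\theta\circ d\beta_j=\kappa\Delta\theta\,dt.
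\end{aligned}\right.
\end{equation}
The coefficients $\nu,\kappa>0$ are the classical ones, see \eqref{nukappa}. The It\^o form of \eqref{NSF} has the additional drifts $\frac12\sum_j(PT_j)^2u$ and $\frac12\sum_jT_j^2\theta$.

A \emph{martingale solution} consists of a filtered probability space, a $J$-dimensional Brownian motion $\beta$, and an adapted process $(u,\theta)$ which is weakly continuous in $L^2$. We require that the norms of $(u,\theta)$ in $L^\infty(\R_+;L^2)$ and of $\nabla(u,\theta)$ in $L^2(\R_+;L^2)$ be bounded by a deterministic constant. The It\^o form must hold against test functions in $C_c^\infty$, taken divergence-free in the first equation.

We measure the fluctuations by
\[
g^\eps=\frac2\eps\big(\sqrt{G^\eps}-1\big),\qquad\text{so that}\qquad\frac{F^\eps-M}{\eps M}=g^\eps+\frac\eps4(g^\eps)^2 .
\]

\begin{theorem}\label{th:main}
Let $\eps\to0$ along a sequence, with $\tau\to0$ and $\tau/\eps\to\gamma\in[0,\infty]$. Let $F^\eps_\ini\ge0$ be deterministic data such that
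\[
H(F^\eps_\ini)\le C_\ini\eps^2,\qquad g^\eps_\ini\rightharpoonup g_\ini\ \text{ weakly in }L^2(Mdvdx).
\]
Set $u_\ini=P\int vg_\ini Mdv$ and $\theta_\ini=\int\big(\frac{|v|^2}{d+2}-1\big)g_\ini Mdv$. Let $F^\eps$ be any solutions to \eqref{B}.
\begin{enumerate}
\item The laws of $g^\eps$ are tight on $L^2_\loc(\R_+\times\R^d;L^2(Mdv))$. Every limit point is the law of
\begin{equation}\label{glim}
g=u\cdot v+\theta\,\frac{|v|^2-d-2}2,
\end{equation}
where $(u,\theta)$ is a martingale solution to \eqref{NSF} with datum $(u_\ini,\theta_\ini)$. Almost surely, for all $t$,
\begin{equation}\label{energy}
\frac12\|u_t\|^2+\frac{d+2}4\|\theta_t\|^2+\int_0^t\Big(\nu\|\nabla u\|^2+\frac{d+2}2\kappa\|\nabla\theta\|^2\Big)ds\le C_\ini .
\end{equation}
\item If $d=2$, the solution to \eqref{NSF} is unique in law, the whole sequence converges, and
\begin{equation}\label{energy2}
\frac12\|u_t\|^2+\int_0^t\big(\nu\|\nabla u\|^2+(\RR_\gamma u,u)\big)ds=\frac12\|u_\ini\|^2 .
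\end{equation}
\item Assume that $\divv(u_\ini\cdot\nabla\xi_j)\neq0$ for some $j$. This holds for instance if $(u_\ini,\xi_j)\ne0$. Then solutions to \eqref{NSF} for different values of $\gamma$ have different laws. In particular, the limit points solve the Stratonovich system without friction if and only if $\gamma=\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}[Two classical models]
For $\gamma=\infty$, \eqref{NSF} is the Stratonovich model of \cite{FL21,HLN19}. It is the Wong--Zakai limit within the incompressible theory \cite{HLN19}, and transport noise of this type has been derived from two-scale fluid equations in \cite{FP22,DP22}. For $\gamma=0$, the total It\^o correction is $\frac12P\divv(a\nabla u)$ with $a=\sum_j\xi_j\otimes\xi_j$. This is the form of the second-order term in \cite{MR04,Memin14}. The two corrections differ by a Leray projection between the two derivatives. Theorem~\ref{th:main} shows that both are limits of the same gas, identifies the parameter that selects between them, and gives the equations in between. The kinetic scaling $\tau=\eps^2$ selects $\gamma=0$.
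\end{remark}

\begin{remark}[Acoustic damping]
The symbol of $\sigma_\gamma$ is the limit of the normalized power spectrum $4/(4+\tau^2\omega^2)$ of the pilot, evaluated at the acoustic frequency $\omega=c|k|/\eps$. The quantity $\divv T_ju$ is a source of sound of the type introduced by Lighthill \cite{Lighthill52}. Thus $(\RR_\gamma u,u)$ can be read as a radiated power. The temperature equation has no such term, because transport preserves the Boussinesq relation.
\end{remark}

\begin{remark}[Diffusion-approximation for kinetic equations]
The perturbed test-function method of \cite{PSV77} was applied to kinetic equations in \cite{DV12}, and to a non-linear radiative transfer equation in \cite{DDV16}. Perturbations of order one of the equilibrium are treated in \cite{CV,DV21}. In \cite{CV,DV21} the equation is linear and the convergence holds in a Sobolev space of negative order. Caillerie and Vovelle point to the lack of strong convergence as the obstacle to non-linear problems. In all these works mass is the only conserved quantity and the limit is a scalar equation. Here the perturbation is of a different form, chosen so that it conserves entropy. The conservation of momentum and energy brings in the second singular operator $\W/\eps$, which has to be included in the equations for the correctors.
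\end{remark}

\begin{remark}[Hydrodynamic and low Mach number limits]
The deterministic limit was initiated in \cite{BGL93} and completed in \cite{GSR04,GSR09,LM10}. Renormalized solutions with a white-noise force are constructed in \cite{PSS18}, and compressible fluids with transport noise are studied in \cite{BFHZ22}. The low Mach number limit with a stochastic forcing of order zero is treated in \cite{BFH16,Mensah17}, where no friction appears. We know of no earlier derivation of the Navier--Stokes equations with transport noise from a kinetic equation.

Several ideas below are borrowed. The estimates of Section~\ref{sec:laws} follow the strategy of \cite{GSR09}. We prove them in a form that is pointwise in $(t,x)$, so that the noise plays no role in them. The use of dispersion to obtain equi-integrability comes from \cite{GSR02}. Lemma~\ref{lem:acoustic} is an argument of RAGE type, as in \cite{Feireisl10}.
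\end{remark}

\begin{remark}[What is left open]
In dimension three we do not prove that $\int_0^t(\RR_\gamma u,u)ds$ can be added to the left-hand side of \eqref{energy}. Our proof also uses the dispersion of sound in $\R^d$, and does not cover the torus.
\end{remark}

The paper is arranged as follows. In Section~\ref{sec:laws} we give a precise form to \eqref{heur}. In Section~\ref{sec:correctors} we construct the correctors and compute $\RR_\gamma$. Section~\ref{sec:tight} contains the compactness arguments and the proof of the first item of Theorem~\ref{th:main}. The other two items are proved in Section~\ref{sec:limit}.

\section{Approximate conservation laws}\label{sec:laws}

\subsection{Notations}

We assume $\eps,\tau\le1/2$. The constants $C$ are deterministic and independent of $\eps$ and $\tau$. They may depend on $C_\ini$, on the $\xi_j$, and on fixed test functions, cut-offs and compact sets. In Sections~\ref{sec:laws} and \ref{sec:correctors} we drop the superscript $\eps$ from $F$, $G$, $g$ and the quantities built on them.

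The scalar product and the norm of $L^2(\R^d)$ are $(\cdot,\cdot)$ and $\|\cdot\|$. We set $\varpi=1+|v|$ and
\[
\la\varphi\ra=\int\varphi Mdv,\qquad\lA\Psi\rA=\iiint\Psi\,bMM_*dvdv_*d\omega,\qquad\delta\varphi=\varphi+\varphi_*-\varphi'-\varphi'_* .
\]
The measure in $\lA\cdot\rA$ is invariant under the collision symmetries $v\leftrightarrow v_*$ and $(v,v_*)\leftrightarrow(v',v'_*)$. The components of $\Upsilon=\big(1,v,\frac{|v|^2-d}{\sqrt{2d}}\big)$ are an orthonormal basis of the collision invariants in $L^2(Mdv)$. Let $\Pi$ be the projection on their span. We use the classical coercivity estimates \cite{BM05,Mouhot06}
\begin{equation}\label{gap}
\la(\varphi-\Pi\varphi)^2\ra\le C\Big\langle\!\!\Big\langle\frac{(\delta\varphi)^2}{1+|v-v_*|}\Big\rangle\!\!\Big\rangle,\qquad\la\varpi(\varphi-\Pi\varphi)^2\ra\le C\lA(\delta\varphi)^2\rA .
\end{equation}
By the second one and the Lax--Milgram theorem, each polynomial $\zeta$ with $\Pi\zeta=0$ determines a unique $\hat\zeta\in L^2(\varpi Mdv)$ with $\Pi\hat\zeta=0$ and
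\begin{equation}\label{hat}
\la\zeta\varphi\ra=\tfrac14\lA\delta\hat\zeta\,\delta\varphi\rA\quad\text{for all }\varphi\in L^2(\varpi Mdv).
\end{equation}
Let $\mathsf A=v\otimes v-\frac{|v|^2}dI$ and $\mathsf B=\frac{|v|^2-d-2}2v$. By invariance under the orthogonal group, $\la\hat{\mathsf A}_{ij}\mathsf B_k\ra=\la\hat{\mathsf B}_k\mathsf A_{ij}\ra=0$, and there are $\nu,\kappa>0$ such that
\begin{equation}\label{nukappa}
\la\hat{\mathsf A}_{ij}\mathsf A_{kl}\ra=\nu\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac2d\delta_{ij}\delta_{kl}\big),\qquad\la\hat{\mathsf B}_i\mathsf B_j\ra=\tfrac{d+2}2\kappa\,\delta_{ij}.
\end{equation}

We decompose $v_i\Upsilon=W_i\Upsilon+\Lambda_i$, where $W_i=\la v_i\Upsilon\otimes\Upsilon\ra$ and $\Pi\Lambda_i=0$. The acoustic operator $\W=\sum_iW_i\partial_i$ is skew-adjoint on $L^2(\R^d;\R^{d+2})$. It is given by
\begin{equation}\label{W}
\W(\rho,u,\vartheta)=\big(\divv u,\ \nabla(\rho+\sqrt{2/d}\,\vartheta),\ \sqrt{2/d}\,\divv u\big).
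\end{equation}
Let $\sP$ be the orthogonal projection on $\ker\W$. An element $U$ of $\ker\W$ is identified with the pair $(u,\theta)$, $\divv u=0$, for which $\Upsilon\cdot U$ is the right-hand side of \eqref{glim}. If $\phi\in\ker\W$ corresponds to $(\varphi,\chi)$, then $(U,\phi)=(u,\varphi)+\frac{d+2}2(\theta,\chi)$.

\subsection{Relative entropy estimates}

Let $q=2\eps^{-2}(\sqrt{G'G'_*}-\sqrt{GG_*})$. We introduce the following functions of $(t,x)$:
\[
\sh=\eps^{-2}\la h(G)\ra,\qquad\sq=\lA q^2\rA^{1/2},\qquad\ell=\sh+\sq .
\]
We have $h(G)\ge(\sqrt G-1)^2$ and $\frac14(X-Y)\ln(X/Y)\ge(\sqrt X-\sqrt Y)^2$. Hence \eqref{entropy} gives
\begin{equation}\label{apriori}
\la g^2\ra\le4\sh,\qquad\int\sh(t)\,dx+\frac14\int_0^t\!\!\int\sq^2dxds\le C_\ini .
\end{equation}
Expanding the definitions, we also find
\begin{equation}\label{identities}
\frac{\delta g}\eps=\frac12(g'g'_*-gg_*)-q,\qquad G'G'_*-GG_*=\eps^2q\sqrt{GG_*}+\frac{\eps^4}4q^2 .
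\end{equation}

\begin{lemma}\label{lem:static}
Let $\sm=\min\big(g^2,\eps^{-1}e^{|v|^2/16}|g|\big)$. For all $k,V\ge1$ and almost all $(t,x)$,
\begin{gather}
\la(g-\Pi g)^2\ra^{1/2}\le C\eps\ell,\label{relax}\\
\la\varpi^k\sm\ra+\|\sm\|_{L^2(|v|\le V)}+\la\varpi^2g^2\ra\le C_{k,V}\,\ell .\label{weights}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:static}]
Insert the first identity of \eqref{identities} in the first inequality of \eqref{gap}. Since $b\le1+|v-v_*|$, we obtain the bound $C\eps(\la g^2\ra+\sq)$, which is \eqref{relax}.

At each $v$, either $|g|\le2|\Pi g|$ or $|g|\le2|g-\Pi g|$. Therefore
\[
\sm\le4(\Pi g)^2+2\eps^{-1}e^{|v|^2/16}|g-\Pi g| .
\]
Now $|\Pi g|\le C\varpi^2\sh^{1/2}$ and $\varpi^ke^{|v|^2/16}\in L^2(Mdv)$. The two bounds on $\sm$ then follow from \eqref{relax}.

Where $G\le e^{2+|v|^2/8}$, we have $g^2\le C\sm$. Elsewhere, $h(G)\ge G(1+|v|^2/8)$ and $\eps^2g^2\le4G$, so that $\varpi^2g^2\le C\eps^{-2}h(G)$. This gives the last bound.
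\end{proof}

\subsection{Equation for the moments}

For $R\ge2$, let $\Gamma_R\in C^1(\R_+)$ satisfy $\Gamma_R(y)=y-1$ on $[0,R]$, $0\le\Gamma_R'\le1$, and $\Gamma'_R=0$ on $[2R,\infty)$. The function $f_R=\Gamma_R(G)/\eps$ satisfies $|f_R|\le C_R\min(|g|,1/\eps)$. By \eqref{identities},
\begin{equation}\label{eqf}
\big(\eps\partial_t+(v+\eps\xi^\eps)\cdot\nabla_x\big)f_R=S_R:=\Gamma_R'(G)\iint\Big(q\sqrt{GG_*}+\frac{\eps^2}4q^2\Big)bM_*dv_*d\omega .
\end{equation}
Let $\bar q=\iint q\,bM_*dv_*d\omega$ and $\tilde q=(\iint q^2bM_*dv_*d\omega)^{1/2}$, so that $\la\tilde q^2\ra=\sq^2$. We write $\sqrt{G_*}=1+\eps g_*/2$ and use \eqref{weights}. For $|v|\le V$, this gives
\begin{equation}\label{S}
|\bar q|\le C\tilde q,\qquad\big|S_R-\Gamma_R'(G)\sqrt G\,\bar q\big|\le C\big(\eps\tilde q\,\ell^{1/2}+\eps^2\tilde q^2\big).
\end{equation}
In particular, $S_R$ and $f_RS_R$ are bounded in $L^1_\loc(\R_+\times\R^{2d})$.

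We write $f,S,\Gamma$ when $R=2$, and we set $n=(f-g)/\eps$. On $\{G\le2\}$ we have $n=g^2/4$. On $\{G>2\}$ we have $|g|\ge1/(C\eps)$ and $|n|\le C|g|/\eps$. In both cases $|n|\le C\sm$.

Let $K=\{|v|^2\le16|\ln\eps|\}$. For each polynomial $p$, we have $\la p^2\one_{K^c}\ra\le C\eps^4$. Define
\[
U=\la\Upsilon\one_Kf\ra,\qquad\bF_i=\eps^{-1}\la\Lambda_i\one_Kf\ra,\qquad\bD=\eps^{-1}\la\Upsilon\one_KS\ra .
\]
Then \eqref{eqf} yields the exact equation
\begin{equation}\label{eqU}
\partial_tU+\frac1\eps\W U+\xi^\eps\cdot\nabla U+\sum_i\partial_i\bF_i=\bD .
\end{equation}

\begin{lemma}\label{lem:flux}
Let $\sr=\la(\varpi g^2+\varpi^5\sm)\one_{G>2}\ra$, which is at most $C\ell$. For almost all $(t,x)$,
\begin{gather}
|U|\le C\sh^{1/2},\qquad\la|f-\Upsilon\cdot U|\ra\le C\eps(\ell+\sh^{1/2}),\label{Ubound}\\
\bF_i=\tfrac18\lA\delta\hat\Lambda_i\,(g'g'_*-gg_*)\rA-\la\hat\Lambda_i\bar q\ra+\la\Lambda_in\ra+O(\eps\sh^{1/2}),\qquad|\bF_i|\le C(\ell+\eps\sh^{1/2}),\label{Fbound}\\
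|\bD|\le C\sq\big(\eps|\ln\eps|\,\sq+\eps+\sr^{1/2}\big).\label{Dbound}
\end{gather}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:flux}]
The first bound follows from $|f|\le C|g|$. Removing the cut-off $\one_K$ changes $U$ by $O(\eps^2\sh^{1/2})$ and $\bF_i$ by $O(\eps\sh^{1/2})$. Since $f=g+\eps n$, Lemma~\ref{lem:static} gives the rest of \eqref{Ubound}, and
\[
\bF_i=\eps^{-1}\la\Lambda_ig\ra+\la\Lambda_in\ra+O(\eps\sh^{1/2}).
\]
The bound on $\bF_i$ follows from \eqref{relax}, because $\Pi\Lambda_i=0$. The formula for $\bF_i$ follows from \eqref{hat}, \eqref{identities} and the identity $\frac14\lA q\,\delta\varphi\rA=\la\varphi\bar q\ra$, which is a consequence of the collision symmetries.

In $\bD$, the term containing $q^2$ is bounded by $C\eps|\ln\eps|\sq^2$. The other term is
\[
\eps^{-1}\lA\Upsilon\one_K\Gamma'(G)\,q\sqrt{GG_*}\rA .
\]
Let $\mathcal G$ be the set where $|v|^2+|v_*|^2\le16|\ln\eps|$ and $G,G_*,G',G'_*\le2$. It is invariant under the collision symmetries, and $\one_K\Gamma'(G)=1$ on it. Since $\Upsilon+\Upsilon_*$ is conserved in a collision,
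\[
\lA\one_{\mathcal G}\Upsilon q\sqrt{GG_*}\rA=\tfrac14\lA\one_{\mathcal G}(\Upsilon+\Upsilon_*)q(\sqrt{GG_*}-\sqrt{G'G'_*})\rA=-\tfrac{\eps^2}8\lA\one_{\mathcal G}(\Upsilon+\Upsilon_*)q^2\rA .
\]
So $\mathcal G$ contributes at most $C\eps|\ln\eps|\sq^2$ to $\bD$.

By the Cauchy--Schwarz inequality and $\Gamma'(G)^2G\le4$, the complement of $\mathcal G$ contributes at most $2\sq I^{1/2}$, where $I=\eps^{-2}\lA\one_{\mathcal G^c}|\Upsilon|^2G_*\rA$. Where $G_*>2$ we have $\eps^{-2}G_*\le Cg_*^2$, so this part of $I$ is at most $C\la\varpi g^2\one_{G>2}\ra$. Where $G_*\le2$, we bound $|\Upsilon|^2$ by the invariant quantity $C(1+|v|^2+|v_*|^2)^2$, and $\one_{\mathcal G^c}$ by
\[
\one_{|v|^2+|v_*|^2>16|\ln\eps|}+\one_{G>2}+\one_{G'>2}+\one_{G'_*>2}.
\]
By symmetry, this part of $I$ is at most $C\eps^2+C\eps^{-2}\la\varpi^5\one_{G>2}\ra$. Finally $\eps^{-2}\le C\sm$ on $\{G>2\}$. Hence $I\le C(\eps^2+\sr)$, which proves \eqref{Dbound}.
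\end{proof}

We record the consequences of Lemma~\ref{lem:flux} that will be used. For all $t$, $\|U_t\|\le C$. The map $t\mapsto U_t$ is continuous in $L^1_\loc$, hence weakly continuous in $L^2$. Let
\[
\NN_t(\phi)=\sum_i\int\bF_i(t)\cdot\partial_i\phi\,dx+\int\bD(t)\cdot\phi\,dx .
\]
We have $|\bF|+|\bD|\le C(\sh+\sq^2+\sh^{1/2}+\sq)$, which is bounded in $L^1(0,T;L^1+L^2)$. Thus there is a function $a^\eps$ with
\begin{equation}\label{Nbound}
|\NN_t(\phi)|\le a^\eps(t)\big(\|\phi\|_{H^1}+\|\phi\|_{W^{1,\infty}}\big),\qquad\int_0^Ta^\eps dt\le C_T .
\end{equation}
By density, \eqref{eqU} can be tested against any $\phi$ which is Lipschitz in time with values in $H^3(\R^d)$:
\begin{equation}\label{weak}
\frac d{dt}(U,\phi)=\big(U,\partial_t\phi+\eps^{-1}\W\phi+\xi^\eps\cdot\nabla\phi\big)+\NN_t(\phi).
\end{equation}
If $\phi\in C^\infty_c$ is fixed, then $\sq\,\sr^{1/2}\le C(\sq^{3/2}+\sq\sh^{1/2})$ and H\"older's inequality give, for $s<t\le T$,
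\begin{equation}\label{Nholder}
\int_s^t|\NN_r(\phi)|dr\le C|t-s|^{1/4}+C\eps|\ln\eps| .
\end{equation}

\section{The perturbed test-function method}\label{sec:correctors}

\subsection{First and second correctors}

Let $\gamma_\eps=\tau/\eps$ and fix $\phi\in C^\infty_c\cap\ker\W$. The generator of $z$ is $\tau^{-1}\mathtt A$, where $\mathtt Az_j=-2z_j$ and $\mathtt A(z_iz_j)=-4z_iz_j$ for $i\ne j$. In view of \eqref{weak}, the operator to be inverted is $\mathtt A+\gamma_\eps\W$. We set
\begin{equation}\label{correctors}
\begin{gathered}
\phi_j=(2-\gamma_\eps\W)^{-1}T_j\phi,\qquad\phi_{ij}=(4-\gamma_\eps\W)^{-1}T_i\phi_j,\\
\phi^\eps(z)=\phi+\sqrt\tau\sum_jz_j\phi_j+\tau\sum_{i\ne j}z_iz_j\phi_{ij}.
\end{gathered}
\end{equation}
The operator $\W$ is skew-adjoint on every $H^k$. So $\phi_j$ and $\phi_{ij}$ are bounded in every $H^k$, whatever the size of $\gamma_\eps$.

\begin{proposition}\label{prop:corr}
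There is a martingale $N^\eps$, with jumps of size $O(\sqrt\tau)$, such that
\begin{equation}\label{semimart}
(U_t,\phi)=(U_0,\phi)+\int_0^t\Big[\sum_j(U_s,T_j\phi_j)+\NN_s(\phi)\Big]ds+N^\eps_t+O(\sqrt\tau).
\end{equation}
Its predictable quadratic variation, and its predictable covariation with $\beta^\eps_j$, are respectively
\begin{equation}\label{brackets}
\sum_j\int_0^t4(U_s,\phi_j)^2ds+O(\sqrt\tau)\qquad\text{and}\qquad\int_0^t2(U_s,\phi_j)ds+O(\sqrt\tau).
\end{equation}
On each interval $[0,T]$, the remainders satisfy deterministic bounds and $|N^\eps|\le C$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:corr}]
We use $\W\phi=0$, $z_j^2=1$ and \eqref{correctors} to compute
\[
\Big(\frac1\tau(\mathtt A+\gamma_\eps\W)+\frac1{\sqrt\tau}\sum_lz_lT_l\Big)\phi^\eps=\sum_jT_j\phi_j+\sqrt\tau\sum_l\sum_{i\ne j}z_lz_iz_jT_l\phi_{ij}.
\]
Let $z^{(j)}$ denote $z$ with the sign of its $j$-th entry changed, and set
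\[
N^\eps_t=\sum_j\int_0^t\big(U_s,\phi^\eps(z^{(j)}(s-))-\phi^\eps(z(s-))\big)d\tilde\pi_j(s).
\]
The integrands are predictable and equal to $-2\sqrt\tau z_j(s-)(U_s,\phi_j)+O(\tau)$. Hence $N^\eps$ is a martingale and \eqref{brackets} holds. We apply \eqref{weak} to $\phi^\eps(z(t))$ between the jumps of $z$, and we add the jumps. This gives
\[
(U_t,\phi^\eps(z(t)))=(U_0,\phi^\eps(z(0)))+\int_0^t\Big[\sum_j(U_s,T_j\phi_j)+O(\sqrt\tau)+\NN_s(\phi^\eps(z(s)))\Big]ds+N^\eps_t .
\]
Since $\|\phi^\eps-\phi\|_{H^3}\le C\sqrt\tau$, the bound \eqref{Nbound} gives \eqref{semimart}. All the other terms of \eqref{semimart} are bounded, hence so is $N^\eps$.
\end{proof}

\subsection{Analysis of the limit generator}

\begin{proposition}\label{prop:gen}
As $\eps\to0$, $\phi_j$ converges in $H^1$ to a limit $\phi_j^\gamma$. Let $U\in\ker\W$ and $\phi$ correspond to $(u,\theta)$ and $(\varphi,\chi)$. Then $\sP T_j\phi$ corresponds to $(PT_j\varphi,T_j\chi)$, and
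\begin{equation}\label{gen}
2(U,\phi_j^\gamma)=(U,T_j\phi),\qquad\sum_j(U,T_j\phi^\gamma_j)=\frac12\sum_j(U,T_j\sP T_j\phi)-(\RR_\gamma u,\varphi).
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:gen}]
By the spectral theorem, $\phi_j^\gamma=(2-\gamma\W)^{-1}T_j\phi$ if $\gamma<\infty$, and $\phi_j^\infty=\frac12\sP T_j\phi$. In all cases $\sP\phi_j^\gamma=\frac12\sP T_j\phi$, which is the first identity of \eqref{gen}.

The operator $T_j$ preserves the relation $\rho+\sqrt{2/d}\,\vartheta=0$. Therefore
\[
T_j\phi=\sP T_j\phi+a_j,\qquad a_j=(0,P^\perp T_j\varphi,0),
\]
and $\sP T_j\phi$ is as stated. This settles the case $\gamma=\infty$.

Let $\gamma<\infty$. By \eqref{W}, $\W^2=c^2\Delta$ on the vectors $(0,\nabla p,0)$. Hence
\[
\phi_j^\gamma=\tfrac12\sP T_j\phi+\tfrac12\sigma_\gamma a_j+\tfrac\gamma4\W\sigma_\gamma a_j .
\]
By density, we may assume $U\in H^1$. Then $(U,T_j\phi_j^\gamma)=-(T_jU,\phi_j^\gamma)$ and $T_jU=\sP T_jU+(0,P^\perp T_ju,0)$. The vector $\W\sigma_\gamma a_j$ is orthogonal to $\ker\W$ and has no velocity component, so it is orthogonal to $T_jU$. The two other terms give \eqref{gen}, by \eqref{R}.
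\end{proof}

\section{Tightness}\label{sec:tight}

\subsection{Time regularity}

Let $\mathbf X$ be a closed ball of $\ker\W$ that contains all the values $\sP U^\eps_t$. With the weak topology of $L^2$, it is a compact metrizable space.

\begin{proposition}\label{prop:tight}
The processes $\sP U^\eps$ are tight in $C(\R_+;\mathbf X)$, and $\sP U^\eps_0$ converges to $(u_\ini,\theta_\ini)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:tight}]
Since $C_c^\infty\cap\ker\W$ is dense in $\ker\W$, it is enough to control the modulus of continuity of $(U^\eps,\phi)$ for $\phi$ in this set. We use \eqref{semimart}. The drift is handled by \eqref{Nholder}. The martingales $N^\eps$ have vanishing jumps and uniformly Lipschitz predictable quadratic variations. They are therefore tight with continuous limit points \cite[VI.4.13 and VI.3.26]{JS03}.

At $t=0$, we have $|f-g|\le C\min(\eps g^2,|g|)$. So $f-g$ is bounded in $L^2(Mdvdx)$ and tends to $0$ in $L^1(Mdvdx)$. It follows that $U_0^\eps\rightharpoonup\la\Upsilon g_\ini\ra$, whose projection by $\sP$ is $(u_\ini,\theta_\ini)$.
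\end{proof}

\subsection{The random flow}

Let $\Phi_{s,t}$ be the flow of $\xi^\eps$ from time $s$ to time $t$. It preserves the Lebesgue measure and is the identity outside a fixed compact set. The field $\xi^\eps$ is large, but its flow moves little during the times that matter for the kinetic transport and for sound. Set
\[
\eta_\eps(T)=\sup\big\{\|\Phi_{s,t}-\mathrm{Id}\|_{C^2};\ s,t\in[0,T],\ |t-s|\le\sqrt\eps\big\}.
\]

\begin{lemma}\label{lem:flow}
For each $T$, $\eta_\eps(T)\to0$ in probability. Moreover $Z^\eps$ is tight in $C(\R_+;\R^J)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Let $Z^i_{s,t}=Z^\eps_i(t)-Z^\eps_i(s)$ and $Z^{ij}_{s,t}=\int_s^tZ^i_{s,r}dZ_j^\eps(r)$. We claim that, for all $p<\infty$,
\begin{equation}\label{moments}
\Big\|\sup_{s\le r\le t}|Z^i_{s,r}|\Big\|_{L^p(\Omega)}\le C_p|t-s|^{1/2},\qquad\|Z^{ij}_{s,t}\|_{L^p(\Omega)}\le C_p|t-s| .
\end{equation}
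If $t-s\le\tau$, this follows from $|\dot Z_i^\eps|=\tau^{-1/2}$. If $t-s>\tau$, the quadratic variation of $\beta_j^\eps$ on $[s,t]$ is $\tau(\pi_j(t)-\pi_j(s))$, whose norm in $L^p(\Omega)$ is at most $C_p|t-s|$. By \eqref{Zbeta} and an integration by parts,
\[
Z^{ij}_{s,t}=\int_s^tZ^i_{s,r}d\beta^\eps_j(r)-\frac{\sqrt\tau}2Z^i_{s,t}z_j(t)+\frac12\int_s^tz_iz_j\,dr .
\]
Then \eqref{moments} follows from \eqref{Zbeta} and the Burkholder--Davis--Gundy inequality.

By the Kolmogorov criterion for rough paths \cite[Theorem~3.1]{FH20}, there are random variables $L_\eps$, bounded in probability, such that
\[
|Z^i_{s,t}|\le L_\eps|t-s|^{2/5},\qquad|Z^{ij}_{s,t}|\le L_\eps^2|t-s|^{4/5}\qquad\text{on }[0,T].
\]
This gives the tightness of $Z^\eps$. We now use Davie's estimate \cite[Theorem~10.14]{FV10}. It states that, under these bounds and for $V_j\in C^3_b$, the solutions of $\dot y=\sum_jV_j(y)\dot Z^\eps_j$ satisfy $|y_t-y_s|\le CL_\eps|t-s|^{2/5}$ whenever $L_\eps|t-s|^{2/5}\le1$, with $C$ depending only on the $V_j$. We apply it to the system solved by $(\Phi_{s,t},\nabla\Phi_{s,t}-I,\nabla^2\Phi_{s,t})(x)$, cut off smoothly outside the unit ball in the last two components. If $L_\eps\eps^{1/5}$ is small, the cut-off is not reached, and $\|\Phi_{s,t}-\mathrm{Id}\|_{C^2}\le CL_\eps\eps^{1/5}$ for $0\le t-s\le\sqrt\eps$. The same bound then holds for the inverse maps $\Phi_{t,s}$.
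\end{proof}

\subsection{Decay of the acoustic waves}

In this subsection and the next one the arguments are deterministic. We fix one realization of $(F^\eps,z)$ for each $\eps$, in such a way that
\begin{equation}\label{goodflow}
\eta_\eps(T)\to0\quad\text{for all }T .
\end{equation}
When working on $[0,T]$, we write $\eta$ for $\eta_\eps(T+1)$ and we take $\eps$ small.

\begin{lemma}\label{lem:acoustic}
If $\psi\in L^2$ is orthogonal to $\ker\W$, then $\int_0^T|(U^\eps_t,\psi)|dt\to0$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:acoustic}]
By density, we may assume $\psi\in H^4$. Let $\psi_s=e^{s\W}\psi$, which has the same Sobolev norms as $\psi$. Fix $\lambda\ge1$, $s\in[0,\lambda]$ and $t\in[0,T]$. On $[t,t+\eps s]$, we use in \eqref{weak} the test function
\[
\Psi(t+\eps r)=\psi_{s-r}\circ\Phi_{t+\eps r,t},\qquad0\le r\le s .
\]
The composition with the flow cancels the term in $\xi^\eps$. What remains is
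\[
\partial_t\Psi+\xi^\eps\cdot\nabla\Psi+\eps^{-1}\W\Psi=\eps^{-1}\big[\W(\psi_{s-r}\circ\Phi_{t+\eps r,t})-(\W\psi_{s-r})\circ\Phi_{t+\eps r,t}\big],
\]
whose norm in $L^2$ is at most $C\eta/\eps$. Also $\|\Psi(t+\eps s)-\psi\|\le C\eta$. With \eqref{Nbound}, we obtain
\[
|(U^\eps_{t+\eps s},\psi)-(U^\eps_t,\psi_s)|\le C\lambda\eta+C\int_t^{t+\eps\lambda}a^\eps dr .
\]
We integrate in $t\in[0,T]$ and average in $s\in[0,\lambda]$:
\begin{equation}\label{rage}
\int_0^T|(U^\eps_t,\psi)|dt\le C\lambda(\eta+\eps)+\int_0^T\Big(\frac1\lambda\int_0^\lambda(U^\eps_t,\psi_s)^2ds\Big)^{1/2}dt .
\end{equation}
The average on the right is at most $\|U^\eps_t\|^2$ times the Hilbert--Schmidt norm of $\lambda^{-1}\int_0^\lambda\psi_s\otimes\psi_s\,ds$. The square of this norm is $\lambda^{-2}\int_0^\lambda\int_0^\lambda(\psi_{s-s'},\psi)^2dsds'$. On $(\ker\W)^\perp$, the symbol of $\W$ has the eigenvalues $\pm ic|k|$. So $(\psi_s,\psi)\to0$ as $|s|\to\infty$, by the Riemann--Lebesgue lemma. We conclude by letting $\eps\to0$ and then $\lambda\to\infty$ in \eqref{rage}.
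\end{proof}

\subsection{Strong convergence}

\begin{proposition}\label{prop:strong}
Assume \eqref{goodflow}, and assume that $\sP U^\eps\to U$ in $C(\R_+;\mathbf X)$. Let $U$ correspond to $(u,\theta)$ and let $g=\Upsilon\cdot U$. Then $g^\eps\to g$ in $L^2_\loc(\R_+\times\R^d;L^2(\varpi Mdv))$, and \eqref{energy} holds. If $\phi\in C_c^\infty\cap\ker\W$ corresponds to $(\varphi,\chi)$, then for all $t$,
\begin{equation}\label{Nlimit}
\int_0^t\NN_s(\phi)ds\to\int_0^t\Big[(u\otimes u-\nu\nabla u,\nabla\varphi)+\frac{d+2}2(u\theta-\kappa\nabla\theta,\nabla\chi)\Big]ds .
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop:strong}]
By Lemma~\ref{lem:acoustic}, we have
\begin{equation}\label{weakcv}
(U^\eps,\psi)\to(U,\psi)\ \text{ in }L^1_\loc(\R_+)\text{, for all }\psi\in L^2 .
\end{equation}

\emph{Step 1: characteristics.} For $|s|\le1$, let $X_s=X_s(t,x,v)$ solve $\partial_sX=v+\eps\xi^\eps(t+\eps s,X)$ with $X_0=x$. The map $(t,x,v)\mapsto(t+\eps s,X_s,v)$ preserves the Lebesgue measure. If we write $X_s=\Phi_{t,t+\eps s}(Y_s)$, then
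\[
\partial_sY=\big(\nabla\Phi_{t,t+\eps s}(Y)\big)^{-1}v .
\]
The matrix in this equation is within $C\eta$ of the identity in $C^1$. By Gr\"onwall's lemma, for $|v|\le V$,
\begin{equation}\label{char}
X_s=x+sv+O(\eta),\qquad\nabla_vX_s=s\,(I+O(\eta)).
\end{equation}
Thus, for $s\ne0$, the map $v\mapsto X_s$ is injective on $\{|v|\le V\}$, with Jacobian at least $|s|^d/2$. For $0<s\le1$, equation \eqref{eqf} gives, almost everywhere,
\begin{equation}\label{duhamel}
f_R^\eps(t+\eps s,X_s,v)-f_R^\eps(t,x,v)=\int_0^sS_R^\eps(t+\eps r,X_r,v)dr .
\end{equation}
The same formula holds for $(f^\eps_R)^2$, with source $2f_R^\eps S_R^\eps$. By \eqref{S}, both right-hand sides are $O(s)$ in $L^1_\loc$.

\emph{Step 2: equi-integrability.} Let $E\subset[0,T]\times\{|x|\le V\}$ be measurable, with sections $E_t$. We use \eqref{duhamel} for $(f_R^\eps)^2$ and the change of variable $y=X_s$:
\[
\int_E\int_{|v|\le V}(f_R^\eps)^2\le Cs+\int_0^T\!\!\int_{|y|\le2V+1}\int_{|v|\le V}(f_R^\eps)^2(t+\eps s,y,v)\,\one_{E_t}\big(X_{-s}(t+\eps s,y,v)\big)dvdydt .
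\]
For fixed $(t,y)$, the indicator selects a set of velocities of measure at most $2s^{-d}|E_t|$. Since $(f_R^\eps)^2\le C\sm^\eps$, \eqref{weights} gives
\begin{equation}\label{L2v}
\|(f_R^\eps)^2\|_{L^2(|v|\le V)}\le C\ell^\eps .
\end{equation}
By \eqref{apriori}, $\int_{|y|\le2V+1}\ell^\eps dy$ is bounded in $L^2(0,T+1)$. The Cauchy--Schwarz inequality, in $v$ and then in $t$, yields
\begin{equation}\label{equi}
\int_E\int_{|v|\le V}(f_R^\eps)^2\le Cs+Cs^{-d/2}|E|^{1/2}\qquad\text{for all }s\in(0,1].
\end{equation}

Now let $E'$ be a subset of $[0,T]\times\{|x|\le V\}\times\{|v|\le V\}$. Let $E$ be the set of $(t,x)$ where the section of $E'$ has measure larger than $|E'|^{1/2}$. Then $|E|\le|E'|^{1/2}$. We use \eqref{equi} on $E$ and \eqref{L2v} outside $E$:
\[
\int_{E'}(f_R^\eps)^2\le Cs+C(1+s^{-d/2})|E'|^{1/4}.
\]
So $(f_R^\eps)^2$ is equi-integrable on compact sets, for each $R$. For $R>e$ we have
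\[
(g^\eps)^2\le4(f_R^\eps)^2+\frac{4h(G^\eps)}{\eps^2(\ln R-1)} .
\]
Letting $R\to\infty$, we see that $(g^\eps)^2$ is equi-integrable on the compact subsets of $\R_+\times\R^{2d}$.

\emph{Step 3: convergence of $g^\eps$.} Choose $\Upsilon^*\in C^\infty_c(\{|v|<1\};\R^{d+2})$ such that $\Theta:=\Upsilon^*\otimes\Upsilon$ satisfies $\int\Theta\,dv=I$. Fix $s\in(0,1]$. By \eqref{Ubound}, $f^\eps-\Upsilon\cdot U^\eps\to0$ in $L^1_\loc$. We multiply \eqref{duhamel} by $\Upsilon^*$ and integrate in $v$:
\[
U^\eps(t,x)=\int\Theta(v)\,U^\eps(t+\eps s,X_s(t,x,v))\,dv+O(s)+o(1)\quad\text{in }L^1_\loc .
\]
By \eqref{char}, the map $v\mapsto(X_s-x)/s$ tends to the identity in $C^1(\{|v|\le2\})$, uniformly in $(t,x)$. We use it as a change of variable. Since $U^\eps$ is bounded in $L^\infty_tL^2_x$, this replaces $X_s$ by $x+sv$, up to an error that tends to $0$ uniformly.

The integral is then a convolution of $U^\eps(t+\eps s)$ with a fixed smooth kernel. By \eqref{weakcv} and dominated convergence, it tends to $\int\Theta(v)U(t,x+sv)dv$ in $L^1_\loc$. This function tends to $U$ as $s\to0$. Hence $U^\eps\to U$ in $L^1_\loc$.

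By \eqref{Ubound} and $f^\eps=g^\eps+\eps n^\eps$, we get $g^\eps\to g$ in $L^1_\loc$. By Step~2, the convergence holds in $L^2$ on compact sets. The bound on $\la\varpi^2(g^\eps)^2\ra$ in \eqref{weights} controls the large velocities, and the first claim follows.

\emph{Step 4: dissipation.} Along a subsequence, $q^\eps\rightharpoonup q$ weakly in $L^2$ for the measure $bMM_*dvdv_*d\omega dxdt$. The factor $\Gamma'(G^\eps)\sqrt{G^\eps}$ is bounded and tends to $1$ in measure. So $S^\eps\rightharpoonup\bar q$ weakly in $L^1_\loc$, by \eqref{S}. We test \eqref{duhamel} against a continuous function with compact support, move the characteristics onto that function, and use \eqref{char}. In the limit,
\[
g(t,x+sv,v)-g(t,x,v)=\int_0^s\bar q(t,x+rv,v)dr .
\]
Therefore
\begin{equation}\label{qlimit}
\bar q=v\cdot\nabla_xg=\mathsf A:\nabla u+\mathsf B\cdot\nabla\theta=:\zeta .
\end{equation}
In particular $\nabla\theta$ and the symmetric part of $\nabla u$ are in $L^2$, and so is $\nabla u$ by Korn's identity. By \eqref{hat} and the Cauchy--Schwarz inequality,
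\[
\la\hat\zeta\zeta\ra=\tfrac14\lA q\,\delta\hat\zeta\rA\le\big(\tfrac14\lA q^2\rA\big)^{1/2}\la\hat\zeta\zeta\ra^{1/2}.
\]
With \eqref{nukappa}, this gives
\[
\tfrac14\lA q^2\rA\ge\tfrac\nu2|\nabla u+\nabla u^T|^2+\tfrac{d+2}2\kappa|\nabla\theta|^2 .
\]
Along a further subsequence, $\eps^{-2}h(G^\eps)\to g^2/2$ almost everywhere. Fatou's lemma and \eqref{apriori} give \eqref{energy} for almost all $t$. By weak continuity it holds for all $t$.

\emph{Step 5: defects and fluxes.} The set $\{G^\eps>2\}$ has measure $O(\eps^2)$ in each compact set. By Step~2, the contribution of $\{|v|\le V\}$ to $\sr^\eps$ tends to $0$ in $L^1_\loc$. By \eqref{weights}, the contribution of $\{|v|>V\}$ is at most $C\ell^\eps/V$. Hence $\sr^\eps\to0$ in $L^1_\loc$, and $\bD^\eps\to0$ in $L^1_\loc$ by \eqref{Dbound}.

In the same way, $n^\eps\to g^2/4$ in $L^1$ on compact sets and $|n^\eps|\le C\sm^\eps$. So $\la\Lambda_in^\eps\ra\to\frac14\la\Lambda_ig^2\ra$ in $L^1_\loc$. Since $b\le\varpi\varpi_*$, Step~3 gives the convergence in $L^1_\loc$ of the first term of \eqref{Fbound}. The limit $g$ is a collision invariant, so $g'g'_*-gg_*=\frac12\delta(g^2)$. By \eqref{hat}, the limit of this first term is also $\frac14\la\Lambda_ig^2\ra$. Together with \eqref{qlimit}, we obtain
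\[
\bF^\eps_i\rightharpoonup\tfrac12\la\Lambda_ig^2\ra-\la\hat\Lambda_i\zeta\ra\quad\text{weakly in }L^1_\loc .
\]
The limit depends only on $U$, so the whole sequence converges. Finally,
\[
\sum_i\Lambda_i\cdot\partial_i\phi=\mathsf A:\nabla\varphi+\mathsf B\cdot\nabla\chi,\qquad\tfrac12\la\mathsf Ag^2\ra=u\otimes u-\tfrac{|u|^2}dI,\qquad\tfrac12\la\mathsf Bg^2\ra=\tfrac{d+2}2u\theta .
\]
These identities, \eqref{nukappa} and $\divv\varphi=0$ give \eqref{Nlimit}.
\end{proof}

\subsection{Convergence to the solution of a martingale problem}

We prove the first item of Theorem~\ref{th:main}. By Proposition~\ref{prop:tight} and Lemma~\ref{lem:flow}, every subsequence has a further subsequence along which
\[
\big(\sP U^\eps,\ Z^\eps,\ (\eta_\eps(T))_{T\in\mathbb N}\big)
\]
converges in law to some $(U,\beta,0)$. This triple is a measurable function of $(F^\eps,z)$, which takes its values in a Polish space. By the extended Skorokhod theorem \cite[Corollary~6.12]{Kallenberg02}, we can realize copies of the pairs $(F^\eps,z)$ on one probability space, so that the convergence is almost sure. Proposition~\ref{prop:strong} then applies almost surely. This proves the convergence in law of $g^\eps$ along the subsequence, hence its tightness, and the bound \eqref{energy}.

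It remains to identify the equation. Let $\phi\in C^\infty_c\cap\ker\W$ correspond to $(\varphi,\chi)$. By \eqref{semimart}, \eqref{gen}, \eqref{weakcv} and \eqref{Nlimit}, $N^\eps_t$ converges almost surely to
\begin{multline*}
N_t=(U_t-U_0,\phi)-\int_0^t\Big[\frac12\sum_j(U,T_j\sP T_j\phi)-(\RR_\gamma u,\varphi)\Big]ds\\
-\int_0^t\Big[(u\otimes u-\nu\nabla u,\nabla\varphi)+\frac{d+2}2(u\theta-\kappa\nabla\theta,\nabla\chi)\Big]ds .
\end{multline*}
By \eqref{gen} and \eqref{weakcv}, the quantities in \eqref{brackets} converge to $\sum_j\int_0^t(U,T_j\phi)^2ds$ and $\int_0^t(U,T_j\phi)ds$. By \eqref{Zbeta}, $\beta^\eps\to\beta$.

The processes $N^\eps$ are uniformly bounded on $[0,T]$, and $\beta^\eps$ has bounded moments of all orders by \eqref{moments}. We can therefore pass to the limit in the martingale identities on $[s,t]$, tested against bounded continuous functions of $(\sP U^\eps,Z^\eps)$ restricted to $[0,s]$. We find that the continuous processes
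\[
\beta_j,\quad\beta_i\beta_j-\delta_{ij}t,\quad N,\quad N^2-\sum_j\int_0^t(U,T_j\phi)^2ds,\quad N\beta_j-\int_0^t(U,T_j\phi)ds
\]
are martingales for the filtration generated by $(U,\beta)$. By L\'evy's theorem, $\beta$ is a Brownian motion. As in \cite{BO07}, we observe that $N-\sum_j\int(U,T_j\phi)d\beta_j$ has zero quadratic variation, so it vanishes. Taking $\chi=0$ and then $\varphi=0$, we obtain the It\^o form of the two equations of \eqref{NSF}. The initial condition is given by Proposition~\ref{prop:tight}. \qed

\section{The limit equation}\label{sec:limit}

\subsection{Uniqueness in dimension two}

Let $d=2$. By Ladyzhenskaya's inequality, $u\otimes u$ and $u\theta$ belong to $L^2(0,T;L^2)$. So the drifts in the It\^o form of \eqref{NSF} are in $L^2(0,T;H^{-1})$, and the It\^o formula for the square of the norm applies \cite[Theorem~4.2.5]{PR07}. In that formula the stochastic integral vanishes, because $(T_ju,u)=0$. The It\^o term $\|PT_ju\|^2$ is cancelled by $((PT_j)^2u,u)$. This gives \eqref{energy2}.

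Let $(u^1,\theta^1)$ and $(u^2,\theta^2)$ be two solutions on the same space, with the same $\beta$ and the same datum. For $w=u^1-u^2$, the same computation gives
\[
\frac12\frac d{dt}\|w\|^2+\nu\|\nabla w\|^2+(\RR_\gamma w,w)=-(w\cdot\nabla u^2,w)\le\nu\|\nabla w\|^2+C\|\nabla u^2\|^2\|w\|^2 .
\]
Since $\RR_\gamma\ge0$, Gr\"onwall's lemma gives $w=0$. Then $\|\theta^1-\theta^2\|^2$ is non-increasing, so $\theta^1=\theta^2$. Uniqueness in law follows from the Yamada--Watanabe theorem \cite{Kurtz07}. Together with the first item, this proves the second item of Theorem~\ref{th:main}. \qed

\subsection{Conclusion}

We prove the third item. Suppose that solutions to \eqref{NSF} for two values $\gamma<\gamma'$ have the same law. Let $\varphi\in C^\infty_c$ be divergence-free. In the filtration generated by $u$, the process $(u_t,\varphi)$ minus its drift is a martingale, and this holds for each of the two drifts. Hence $\int_0^t((\RR_\gamma-\RR_{\gamma'})u_s,\varphi)ds$ is a continuous martingale of finite variation, and it vanishes.

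The operators $\RR_\gamma$, $\RR_{\gamma'}$ are bounded and $u$ is weakly continuous. Differentiating at $t=0$, we obtain $(\RR_\gamma-\RR_{\gamma'})u_\ini=0$. By \eqref{R},
\[
\sum_j\big((\sigma_\gamma-\sigma_{\gamma'})P^\perp(u_\ini\cdot\nabla\xi_j),\,P^\perp(u_\ini\cdot\nabla\xi_j)\big)=0 .
\]
The symbol of $\sigma_\gamma-\sigma_{\gamma'}$ is strictly positive for $k\ne0$. Thus $\divv(u_\ini\cdot\nabla\xi_j)=0$ for all $j$, contrary to the hypothesis.

Finally, $\divv(u_\ini\cdot\nabla\xi_j)$ is a distribution with compact support, and its value on the function $|x|^2/2$ is $(u_\ini,\xi_j)$. So it is non-zero when $(u_\ini,\xi_j)\ne0$. This completes the proof of Theorem~\ref{th:main}. \qed

\end{document}
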